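# Two-complexes with non-positive immersions have coherent fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Wise's conjecture that the fundamental group of a 2-complex with non-positive immersions is coherent. We also prove that its second $L^2$-Betti number vanishes, as predicted by a conjecture attributed to Gromov. More generally, a locally indicable group of cohomological dimension two with vanishing second $L^2$-Betti number is coherent, and its finitely generated subgroups have finite hierarchies ending in trivial groups. The proof uses an $L^2$ notion of relative asphericity that resembles that of Harlander and Rosebrock.

## 1. Introduction

A group is *coherent* if its finitely generated subgroups are finitely presented. It is *homologically coherent* if they are of type $\mathrm{FP}_2(\mathbb Z)$. A 2-complex $X$ has *non-positive immersions* if every compact connected 2-complex $Y$ that immerses in $X$ satisfies $\chi(Y)\le 0$ or $\pi_1Y=1$. We follow the conventions of [JL, §2.4].

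Wise conjectured that $\pi_1X$ is then coherent [W22, Conjecture 1.10]. A conjecture attributed to Gromov predicts that $b_2^{(2)}(\pi_1X)=0$. Both statements are part of [FLS, Conjecture 1.1], which also predicts that two-dimensional groups with $b_2^{(2)}=0$ are coherent.

### Previous results

The best general result is due to Jaikin-Zapirain and Linton [JL, Theorem 1.2]. They proved *homological* coherence for fundamental groups of 2-complexes with non-positive immersions, and for locally indicable groups of cohomological dimension two with $b_2^{(2)}=0$. They deduced coherence when a suitable hierarchy is already known, notably for one-relator groups. For hyperbolic groups, coherence then follows from Gersten's theorem [Ge].

Coherence was also known under negative curvature hypotheses [W04, LW]. For finitely generated groups of cohomological dimension two with $b_2^{(2)}=0$, it was known in the virtually RFRS case [KL, F] and the residually poly-$\mathbb Z$ case [FS]. Fisher, Linton and Sánchez-Peralta [FLS] proved that homological coherence implies $b_2^{(2)}=0$ for two-dimensional virtually RFRS groups.

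### New results

The groups with a *finite hierarchy* form the smallest class that contains the trivial group and contains the fundamental group of every finite graph of groups whose vertex groups are in the class and whose edge groups are finitely generated. All such groups are finitely presented.

**Theorem A.** *Let $X$ be a connected 2-complex with non-positive immersions and let $G=\pi_1X$. Then $b_2^{(2)}(G)=0$, and every finitely generated subgroup of $G$ has a finite hierarchy. In particular, $G$ is coherent.*

This covers all complexes of non-positive sectional curvature, and hence all complexes satisfying Sieradski's coloring test [W04].

**Theorem B.** *Let $G$ be locally indicable, with $\operatorname{cd}G\le2$ and $b_2^{(2)}(G)=0$. Then every finitely generated subgroup of $G$ has a finite hierarchy. In particular, $G$ is coherent.*

The vanishing statement in Theorem A comes from the following result, in which $D$ is the Linnell division ring of $\mathbb QG$.

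**Theorem C.** *Let $G$ be finitely generated, locally indicable and homologically coherent. There are finitely generated subgroups $P_1,\dots,P_k$ with $b_1^{(2)}(P_i)=0$ such that $\bigoplus_iH_2(P_i;D)\to H_2(G;D)$ is onto.*

We do not address the remaining implications of [FLS, Conjecture 1.1].

### Method

Harlander and Rosebrock [HR] prove that a complex is aspherical by first proving that it is aspherical *relative to* a family of subcomplexes, which then carry all of $\pi_2$. In their application these subcomplexes have Euler characteristic zero. Their criterion combines a height function with the requirement that certain graphs be *trees relative to* the pieces.

Theorem C is an $L^2$ analogue of their conclusion. We show that relative $L^2$-asphericity passes through relative trees and through height functions. We then show that these two operations, with products and limits, suffice to build every affine action on $D$. The same construction, applied to $D/\mathbb QG$, gives Theorem B. None of the theorems of [HR] is needed as a lemma.

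Several techniques come from elsewhere. Lemma 2.2 is a version of Hughes's induction as organized in [DHS]. Lemma 3.2 is a version of Dunwoody's resolution argument [DD]. The induction in Proposition 4.1 is modeled on Howie's towers [Ho]. Our definition of relative asphericity is close to $L^2$-independence [J] and uses the language of group pairs [JLS].

**Conventions.** In §§2–6, $G$ is locally indicable and homologically coherent. The letter $B$, with or without decorations, denotes a finitely generated subgroup of $G$. Sets with a group action are nonempty. Modules are left modules unless stated otherwise.

## 2. The division ring

By [JLo] (see also [JL, §2.3]), $\mathbb QG$ embeds in a division ring $D$ which it generates and which has the following properties. For $H\le G$, let $D_H$ be the division subring generated by $\mathbb QH$. Then
$$\text{the sums }\sum_{gH\in G/H}gD_H\ \text{ and }\sum_{Hg\in H\backslash G}D_Hg\ \text{ are direct.}\tag{2.1}$$
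Moreover $b_i^{(2)}(H)=\dim_DH_i(H;D)$, where $H_i(H;D)=\operatorname{Tor}_i^{\mathbb QH}(D,\mathbb Q)$.

Call $C\le G$ *co-indicable* if every finitely generated subgroup $L\not\le C$ has a nonzero homomorphism to $\mathbb Q$ that vanishes on $L\cap C$. This property is invariant under conjugation, and the trivial subgroup has it.

**Lemma 2.1.** *Every nontrivial finitely generated $H\le G$ lies in a co-indicable subgroup $C$ that has a homomorphism $\phi:C\to\mathbb Q$ with $\phi(H)\ne0$.*

*Proof.* A locally indicable group has a Conradian left order, and its convex subgroups form a chain (see [N]). For each nontrivial finitely generated $L$ there is a smallest convex subgroup $C_L$ containing $L$, and a largest convex subgroup $C'_L$ not containing $L$. By Conrad's theorem, $C_L'\lhd C_L$ and $C_L/C_L'$ embeds in $\mathbb R$. Composing with a suitable $\mathbb Q$-linear map gives a homomorphism $C_L\to\mathbb Q$ that kills $C_L'$ but not $L$.

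Take $C=C_H$. If $L\not\le C$, then $C\le C_L'$. Hence $C$ is co-indicable. ∎

Let $C\le G$, and let $\phi:C\to\mathbb Q$ have kernel $N$. Suppose that $H\le C$ is finitely generated and that $\phi(H)$ is generated by $\phi(t)>0$, with $t\in H$. By (2.1), $D_H$ is the Ore division ring of the skew Laurent ring $D_{H\cap N}[t^{\pm1}]$. It therefore embeds in $D_{H\cap N}((t))$. These embeddings are compatible as $H$ grows.

Thus each $d\in D_C$ has an expansion $d=\sum_{q\in\mathbb Q}d_q$ into *components*, indexed by $\phi$-degree. The maps $d\mapsto d_q$ are left $D_N$-linear and have common kernel zero. For $g\in C$ we have $(gd)_q=g\,d_{q-\phi(g)}$.

**Lemma 2.2.** *There is a function $\kappa$ from the finite subsets of $D$ to a well-ordered set with the following property. For every finite $\Delta\not\subseteq\mathbb QG$ there are a co-indicable subgroup $C$, a homomorphism $\phi:C\to\mathbb Q$ and a finite set $\Delta_0\subset D_C$ such that:*

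1. *$\mathbb QG\,\Delta_0=\mathbb QG\,\Delta$;*
2. *$\kappa(\Delta')<\kappa(\Delta)$ for every finite set $\Delta'$ of nonzero components of elements of $\Delta_0$.*

*Proof.* For each ordinal $\alpha$, let $D^{(\alpha)}$ consist of the elements $gd$ with $g\in G$ and $d\in D_H$, where $H$ is finitely generated and satisfies the following condition:

> for every nonzero $\phi:H\to\mathbb Q$, all components of $d$ lie in $\bigcup_{\beta<\alpha}D^{(\beta)}$.

The condition is vacuous for $H=1$, and $D^{(0)}$ consists of the monomials $rg$ with $r\in\mathbb Q$. Each $D^{(\alpha)}$ is invariant under multiplication by monomials on either side.

Let $D'$ be the union of these sets. For $a\in D'$, let $\kappa(a)$ be the least $\alpha$ with $a\in D^{(\alpha)}$. After multiplying $a$ on the left by a group element, we may take $g=1$ in a witnessing expression. We then call $H$ a *source* of $a$. If $\phi$ is defined on a subgroup containing a source $H$, there are two possibilities. Either $\phi(H)=0$ and $a$ is homogeneous of degree zero, or all components of $a$ have smaller $\kappa$.

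We claim that $D'$ is a division ring. For sums and products we induct on $(\kappa(a),\kappa(b))$ in the product order.

*Sums.* It suffices to treat $a+gb$, where $a,b$ have sources $H_1,H_2$. Let $H=\langle H_1,H_2,g\rangle$, and let $\phi:H\to\mathbb Q$ be nonzero. If $\phi$ kills $H_1$ and $H_2$, then $\phi(g)\neq0$ and the components of $a+gb$ are $a$, $gb$ and $0$. Otherwise each component $a_q+gb_{q-\phi(g)}$ lies in $D'$ by induction. Taking a supremum of ordinals gives $a+gb\in D'$.

*Products.* It suffices to treat $ab$, where $a,b$ have sources $H_1,H_2$. For a nonzero $\phi$ on $\langle H_1,H_2\rangle$, each component of $ab$ is a finite sum of products $a_rb_s$. These lie in $D'$ by induction.

*Inverses.* Induct on $\kappa(a)$. Let $a\ne0$ have source $H$, and let $\phi:H\to\mathbb Q$ be nonzero. If $a_r$ is the lowest nonzero component, then $a_r^{-1}\in D'$ by induction. By the geometric series, each component of $a^{-1}$ is a polynomial in $a_r^{-1}$ and the components of $a$.

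Hence $D'=D$. For a finite set $\Delta$, let $\kappa(\Delta)$ be the multiset of the values $\kappa(d)$, $d\in\Delta$. Finite multisets of ordinals are well ordered in such a way that replacing a member by finitely many smaller ones decreases the multiset.

Obtain $\Delta_0$ by multiplying each element of $\Delta$ on the left by a group element so that it has a source. Since $\Delta\not\subseteq\mathbb QG$, the chosen sources generate a nontrivial subgroup. Apply Lemma 2.1 to this subgroup. The resulting $\phi$ is nonzero on at least one source, which gives (2). ∎

## 3. Finitely presented sets and two splitting lemmas

A $B$-set is *finitely presented* (f.p.) if it has finitely many orbits and finitely generated stabilizers. Finite disjoint unions of f.p. sets are f.p. So are their quotients by finitely many orbits of identifications.

For a $B$-set $A$, put
$$I(A)=\ker(\mathbb Q[A]\to\mathbb Q).$$
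If $A$ is f.p., then $I(A)$ is a finitely presented $\mathbb QB$-module, because $\mathbb Q[A]$ is finitely presented and $B$ is of type $\mathrm{FP}_2$.

For f.p. $A$, choose a connected graph $\Gamma$ with vertex set $A$ and finitely many free orbits of edges. The exact sequence
$$0\to H_1(\Gamma;\mathbb Q)\to C_1(\Gamma;\mathbb Q)\to I(A)\to0$$
shows that $H_1(\Gamma;\mathbb Q)$ is a finitely generated module. So we can attach finitely many free orbits of faces to obtain a 2-complex $Z$ with $H_1(Z;\mathbb Q)=0$. We call $Z$ a *model* for $A$. It satisfies $I(A)=C_1(Z)/\partial C_2(Z)$, with rational coefficients.

For a module $M$ and a 1-cocycle $c:B\to M$, let $M_c$ be the set $M$ with the affine action $b*m=bm+c(b)$. A subgroup fixes a point of $M_c$ exactly when $c$ restricts to a coboundary on it.

A $B$-map $f:A\to M_c$ gives a module map
$$\lambda_f:I(A)\to M,\qquad a-a'\mapsto f(a)-f(a').$$
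Every module map $I(A)\to M$ arises in this way for some $c$. The map $f$ factors through a given $B$-map $p:A\to\Omega$ if and only if $\lambda_f$ factors through $p_*:I(A)\to I(\Omega)$. Indeed, if $\lambda_f=\mu p_*$, use $\xi\mapsto f(a_0)+\mu(\xi-p(a_0))$ for a fixed $a_0\in A$.

**Lemma 3.1** (Bieri–Strebel [BS]). *Let $B=N\rtimes\langle t\rangle$, with $t\neq 1$, be generated by $t$ and a finite set $S\subset N$. Put $B_n=\langle t^iSt^{-i}:0\le i\le n\rangle$. For all large $n$, $B$ is the HNN extension of $B_{n+1}$ with stable letter $t$ and associated subgroups $B_n$ and $tB_nt^{-1}$.*

*Proof.* The HNN extension maps onto $B$. The kernel acts freely on the Bass–Serre tree, so it is free. Finitely many relators generate the relation module of $B$, and for large $n$ they hold in the HNN extension. The kernel is then perfect, and hence trivial. ∎

Let $\Omega$ be an $L$-set. Let $(\Omega_j)_{j\in J}$ be a family of subsets indexed by an $L$-set $J$, with $g\Omega_j=\Omega_{gj}$. Adapting the terminology of [HR, Definition 3.2], we say that $\Omega$ is a *tree relative to* this family if the incidence graph is a tree. The incidence graph has vertex set $\Omega\sqcup J$, and $\xi$ is joined to $j$ when $\xi\in\Omega_j$.

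**Lemma 3.2.** *Let $\Omega$ be a tree relative to $(\Omega_j)_{j\in J}$, and let $B\le L$. Every $B$-map from an f.p. set $A$ to $\Omega$ factors through an f.p. set $A_1$ that is a tree relative to a family $(A_\beta)_{\beta\in J_1}$ such that:*

1. *$B$ acts cocompactly on the incidence tree, with finitely generated vertex and edge stabilizers;*
2. *there is a $B$-map $j:J_1\to J$ such that $A_\beta$ maps into $\Omega_{j(\beta)}$.*

*Proof.* Choose $\Gamma$ as above, with at least one edge. Subdivide it equivariantly and extend the map to the new vertices. We can do this so that each edge $e$ has a label $j(e)\in J$, depending equivariantly on $e$, with both ends of $e$ mapping into $\Omega_{j(e)}$. Choose finitely many closed edge paths whose translates span $H_1(\Gamma;\mathbb Q)$.

Suppose one of these paths carries more than one label. It determines a closed walk in the incidence tree of $\Omega$. If a closed walk in a tree visits a vertex only once, it enters and leaves by the same edge. Hence two different cyclic positions on the path have vertices $v,v'$ with the same image in $\Omega$.

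Identify $gv$ with $gv'$ for all $g\in B$, and split the path at these positions into two shorter closed paths. The translates of the new paths still span $H_1$. This holds because the kernel of the map on 0-chains is spanned by the translates of $v-v'$, which is the boundary of one of the two subpaths.

The total length of the paths is unchanged, so this process terminates. Each path then carries a single label. Let $A_1$ be the resulting vertex set, and attach free orbits of faces along the paths to obtain a model $Z$.

Let $J_1$ be the set of components of $Z\setminus A_1$. Each component $\beta$ carries a single label $j(\beta)$. Let $A_\beta$ be the set of vertices in its closure.

The complex $Z$ is a graph of spaces. Its underlying graph $T$ has vertex set $A_1\sqcup J_1$ and one edge for each component of each vertex link. Since $H_1(Z;\mathbb Q)=0$, the graph $T$ is a tree. In particular it has no multiple edges, so it is the incidence graph of $(A_\beta)$.

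The stabilizer of $\beta$ acts freely and cocompactly on the connected graph recording incidences between the edges and faces of $\beta$. The stabilizer of a link component acts freely and cocompactly on that component. So these stabilizers are finitely generated, and (1) follows. ∎

## 4. Building affine actions

We consider classes $\mathcal S$ of pairs $(L,\Omega)$, where $L\le G$ and $\Omega$ is an $L$-set. We assume that $\mathcal S$ is invariant under isomorphism, under conjugation in $G$, and under restriction to subgroups.

A $\mathbb QL$-module $M$ is an *$\mathcal S$-module for $L$* if $(B,M_c)\in\mathcal S$ for all $B\le L$ and all cocycles $c:B\to M$. We call $\mathcal S$ *closed* if it satisfies the following five conditions.

- **(S1) Products.** $\mathcal S$ contains every pair in which $L=1$ or $\Omega$ is a point. If it contains $(L,\Omega_1)$ and $(L,\Omega_2)$, it contains $(L,\Omega_1\times\Omega_2)$.
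- **(S2) Locality.** Suppose that for every $B\le L$, every $B$-map from an f.p. set to $\Omega$ factors through a $B$-set in $\mathcal S$. Then $(L,\Omega)\in\mathcal S$.
- **(S3) Relative trees.** If $\Omega$ is a tree relative to $(\Omega_j)$ and $(\operatorname{Stab}_L(j),\Omega_j)\in\mathcal S$ for all $j$, then $(L,\Omega)\in\mathcal S$.
- **(S4) Height functions.** If $\Omega$ is an $L$-set, $\phi:L\to\mathbb Q$ is a homomorphism and $(\ker\phi,\Omega)\in\mathcal S$, then $(L,\Omega)\in\mathcal S$.
- **(S5) Intersections.** Let $V$ be a left $D_L$-vector space, and let $\pi_i:V\to D$ be $D_L$-linear maps with common kernel zero. If $M_i\subseteq D$ are $\mathcal S$-modules for $L$, then so is $\bigcap_i\pi_i^{-1}(M_i)$.

By (S2), a directed union of $\mathcal S$-modules is an $\mathcal S$-module. By (S2) and (S4), a $\mathbb QL$-module that is an $\mathcal S$-module for $\ker\phi$ is also one for $L$.

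**Proposition 4.1.** *Let $\mathcal S$ be closed and let $C$ be co-indicable. Let $V$ be a $\mathbb QG$-module with $\mathbb QC$-submodules $M\subseteq M^+$. Assume that:*

- *the sum $\overline M=\sum_{gC\in G/C}gM$ is direct;*
- *$(B,M_c^+)\in\mathcal S$ for all $B\le C$ and all cocycles $c:B\to M$.*

*Then for every $B\le G$, every f.p. $B$-set $A$ and every $B$-map $f:A\to\overline M_c$, the composite $A\to V_c$ factors through a $B$-set in $\mathcal S$.*

Taking $M^+=M$ and $V=\overline M$, we see that if $M$ is an $\mathcal S$-module for $C$, then $\overline M$ is an $\mathcal S$-module for $G$.

*Proof.* Choose a model $Z$ for $A$, and regard $\lambda=\lambda_f$ as an equivariant cellular 1-cocycle on $Z$. For $x\in G/C$, let $\lambda_x$ be its coordinate in $xM$.

**Walls.** Form a graph whose vertices are the pairs $(e,x)$, where $e$ is an edge of $Z$ and $\lambda_x(e)\ne0$. Join $(e,x)$ to $(e',x)$ when $e$ and $e'$ lie on a common face. This graph is locally finite, and $B$ acts freely and cocompactly on it. Call its components *walls*.

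There are finitely many orbits of walls, and each edge of $Z$ occurs in finitely many walls. Restricting the appropriate $\lambda_x$ to the edges of a wall $w$, and extending by zero, gives a cellular cocycle $\lambda_w$. We view it as a $\mathbb Q$-linear map $I(A)\to V$. We have $\lambda=\sum_w\lambda_w$.

Let $L\le B$, and let $\mathcal W$ be an $L$-invariant set of walls. Write $E(\mathcal W)$ for the set of edges occurring in these walls. A *resolution of $\mathcal W$ over $L$* consists of a pair $(L,\Omega)\in\mathcal S$, an $L$-map $p:A\to\Omega$ and a $\mathbb QL$-map $\mu:I(\Omega)\to V$ such that:

- $p$ identifies the two ends of every edge outside $E(\mathcal W)$;
- $\mu p_*=\sum_{w\in\mathcal W}\lambda_w$.

It suffices to resolve each $B$-orbit of walls over $B$. We then take the product of the finitely many sets $\Omega$ and add the maps $\mu$.

Fix a wall $w$, with second coordinate $x=g_0C$. Its stabilizer $H\le B$ acts freely and cocompactly on $w$. So $H$ is finitely generated, and $H\le g_0Cg_0^{-1}$.

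Say that two walls *touch* if they contain edges that are equal or lie on a common face. By cocompactness there is a finite set $\Sigma\subset B$ with
$$\{g\in B: gw\text{ touches }w\}=H\Sigma H.$$
We prove by induction on $|\Sigma\cap L|$ that $Lw$ has a resolution over $L$ for every subgroup $L$ with $H\le L\le B$.

**A product construction.** Suppose that $H\le L'\le L$ and that $L'w$ has a resolution over $L'$. For each coset $j=gL'\in L/L'$, translation gives a resolution $(\Omega_j,p_j,\mu_j)$ of $\mathcal W_j=gL'w$ over $gL'g^{-1}$. The families $\mathcal W_j$ partition $Lw$.

The group $L$ acts on $\prod_j\Omega_j$, and $p=(p_j)$ is equivariant. Along each edge of $Z$ only finitely many coordinates of $p$ change. So $p(A)$ lies in the $L$-invariant set $\Pi$ of points that differ from a fixed $p(a_0)$ in finitely many coordinates. Define
$$\mu(\xi-\xi')=\sum_j\mu_j(\xi_j-\xi'_j)\qquad(\xi,\xi'\in\Pi).$$
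This resolves $Lw$, provided that some $L$-invariant subset of $\Pi$ containing $p(A)$ belongs to $\mathcal S$. We verify this in two cases.

*Case (a): $L'$ is the kernel of a homomorphism $L\to\mathbb Q$.* Then $L'$ preserves each factor. The generators of any $B'\le L'$ move only finitely many coordinates of $p(a_0)$. So $\Pi$ is a directed union of $B'$-invariant subsets, each isomorphic to a finite product of the $\Omega_j$. By (S1), (S2) and (S4), $(L,\Pi)\in\mathcal S$.

*Case (b): $L'=\langle H,\Sigma\cap L\rangle$.* Then each family $\mathcal W_j$ is connected under touching, and walls in different families do not touch. Any two edges of $E(\mathcal W_j)$ are therefore joined by a chain of such edges in which consecutive edges lie on a common face. For $k\ne j$, neither these edges nor these faces involve an edge of $E(\mathcal W_k)$. Hence $p_k$ is constant on the endpoints of the edges of $E(\mathcal W_j)$.

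It follows that $p$ maps these endpoints into a single coordinate line $\ell_j\subseteq\Pi$, on which the $j$-th coordinate is arbitrary and all others are fixed. Projection identifies $\ell_j$ with $\Omega_j$, equivariantly for $\operatorname{Stab}_L(j)$.

Put $\Omega=\bigcup_j\ell_j$. Since $Z$ is connected, $\Omega$ contains $p(A)$ and its incidence graph is connected. Around an embedded cycle through $j$, the $j$-th coordinate would change exactly once, which is impossible. So $\Omega$ is a tree relative to $(\ell_j)$, and (S3) gives $(L,\Omega)\in\mathcal S$.

**The induction.** By case (b) we may assume that $L=\langle H,\Sigma\cap L\rangle$. In particular, $L$ is finitely generated.

Suppose that $L\le g_0Cg_0^{-1}$. Then $\sum_{w'\in Lw}\lambda_{w'}$ takes values in $g_0M$. The corresponding affine action on $g_0M^+$ belongs to $\mathcal S$ by hypothesis, and it gives a resolution.

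Otherwise, co-indicability gives a nonzero $\phi:L\to\mathbb Q$ that kills $H$. It is nonzero on some element of $\Sigma\cap L$. The induction hypothesis therefore applies to $L'=\ker\phi$, and case (a) completes the proof. ∎

**Theorem 4.2.** *For every closed class $\mathcal S$, the module $D$ is an $\mathcal S$-module for $G$.*

*Proof.* Call a $\mathbb QG$-submodule of $D$ *good* if it is an $\mathcal S$-module for $G$. By (S5), intersections of good submodules are good. So a subset that lies in some good submodule lies in a smallest one. Taking a directed union, we see that a subset lies in a good submodule as soon as each of its finite subsets does.

It therefore suffices to show that every finite $\Delta\subset D$ lies in a good submodule. We induct on $\kappa(\Delta)$. Proposition 4.1, with $C=1$ and $M=\mathbb Q$, shows that $\mathbb QG$ is good. So assume that $\Delta\not\subseteq\mathbb QG$, and take $C,\phi,\Delta_0$ from Lemma 2.2.

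By induction and the first paragraph, all components of elements of $\Delta_0$ lie in one good submodule $M'$. Put
$$M=\{d\in D_C: d_q\in M'\text{ for all }q\}.$$
This is a $\mathbb QC$-module containing $\Delta_0$. By (S5) it is an $\mathcal S$-module for $\ker\phi$, and hence for $C$. By (2.1) and Proposition 4.1, the submodule $\bigoplus_{gC}gM$ is good. It contains $\Delta$. ∎

## 5. Relative asphericity and Theorem C

For an f.p. $B$-set $A$, put
$$H_i(A)=\operatorname{Tor}_i^{\mathbb QB}(D,\mathbb Q[A]),\qquad W(A)=D_B\otimes_{\mathbb QB}I(A),\qquad h(A)=\dim_{D_B}W(A)<\infty.$$
By Shapiro's lemma, $H_i(A)$ is the direct sum of the spaces $H_i(\operatorname{Stab}_B(a);D)$ over orbit representatives $a$.

Call an f.p. $B$-set $A$ *aspherical* if $\operatorname{Tor}_1^{\mathbb QB}(D,I(A))=0$. The exact sequence
$$H_2(A)\to H_2(B;D)\to\operatorname{Tor}_1^{\mathbb QB}(D,I(A))\to H_1(A)\to H_1(B;D)\to D\otimes_{\mathbb QB} I(A)\tag{5.1}$$
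shows that this holds exactly when $H_2(A)\to H_2(B;D)$ is onto and $H_1(A)\to H_1(B;D)$ is injective.

Call a map $A\to A'$ *tight* if every point outside its image has nontrivial stabilizer. A tight map induces a surjection $W(A)\to W(A')$, because $D_B\otimes_{\mathbb QB}\mathbb Q[B/P]=0$ for $P\ne1$. Any map to an aspherical set can be made tight by deleting the free orbits outside its image. The target remains aspherical, since free orbits contribute nothing to $H_1$ or $H_2$.

Let $\mathcal A$ be the class of pairs $(L,\Omega)$ such that, for every $B\le L$, every $B$-map from an f.p. set to $\Omega$ factors through an aspherical $B$-set.

**Proposition 5.1.** *The class $\mathcal A$ is closed.*

*Proof.* Condition (S2) and the first sentence of (S1) are immediate.

**(S1).** It suffices to prove the following statement.

> $(\dagger)$ Let $A$ be f.p., let $A'$ be aspherical, and let $(B,\Omega)\in\mathcal A$. Then every $B$-map $A\to A'\times\Omega$ factors through an aspherical set.

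Let $a$ be an orbit representative of $A'$, with stabilizer $P$. The fiber of $A$ over $a$ is either empty or an f.p. $P$-set. If it is empty, replace it by a free $P$-orbit mapped to $\Omega$. Factor the map from the fiber to $\Omega$ through an aspherical $P$-set.

Induce these sets up to $B$, and let $A''$ be their disjoint union. Then $H_2(A'')\to H_2(A')$ is onto and $H_1(A'')\to H_1(A')$ is injective. So $A''$ is aspherical.

**(S3).** Apply Lemma 3.2 to $A\to\Omega$. Each $A_\beta$ is an f.p. set for the stabilizer of $\beta$. Equivariantly in $\beta$, factor $A_\beta\to\Omega_{j(\beta)}$ through an aspherical set $A_\beta'$. Glue the sets $A_\beta'$ to $A_1$ along the maps $A_\beta\to A'_\beta$. The resulting pushout $A'$ is f.p., and $A\to\Omega$ factors through it.

Consider the two rows
$$\begin{array}{ccccccc}
\bigoplus\mathbb Q[A_\beta]&\to&\mathbb Q[A_1]\oplus\bigoplus\mathbb Q[A'_\beta]&\to&\mathbb Q[A']&\to&0,\\[2pt]
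\bigoplus\mathbb Q[A_\beta]&\to&\mathbb Q[A_1]\oplus\mathbb Q[J_1]&\to&\mathbb Q&\to&0.
\end{array}$$
Both are exact, and the first maps onto the second by identities and augmentations. The second is the augmented chain complex of a tree, so its left map is injective. The snake lemma gives $I(A')\cong\bigoplus_\beta I(A_\beta')$. By Shapiro's lemma, $A'$ is aspherical.

**(S4).** Let $B\le L$, and let $f:A\to\Omega$ be a $B$-map with $A$ f.p. We may assume that $\phi(B)\neq0$. Write $B=N\rtimes\langle t\rangle$ with $N=B\cap\ker\phi$, and define $B_n$ as in Lemma 3.1.

Present $A$ by finitely many generating points and finitely many relations $ga=a$. There is an $m\ge1$ such that each of the elements $g$ occurring here satisfies
$$t^pg=bt^q\qquad\text{for some }b\in B_m\text{ and }0\le p,q\le m.$$

We construct f.p. $B_n$-sets $Y_n$, equivariant maps $f_n:Y_n\to\Omega$, and maps $\iota,\tau:Y_n\to Y_{n+1}$. Let $Y_0$ be the free $B_0$-set on the generating points of $A$, with $f_0$ induced by $f$.

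Given $Y_n$, let $Y_{n+1}^\circ$ be the $B_{n+1}$-set generated by symbols $\iota y$ and $\tau y$, for $y\in Y_n$, subject to
$$\iota(by)=b\,\iota y,\qquad\tau(by)=(tbt^{-1})\,\tau y\qquad(b\in B_n).$$
For $n\geq1$ impose also $\iota\tau y=\tau\iota y$ for $y\in Y_{n-1}$. When $n+1=m$, impose in addition
$$b\,\tau^q\iota^{m-q}a=\tau^p\iota^{m-p}a\tag{5.2}$$
for each defining relation of $A$, with $b,p,q$ as chosen above.

The set $Y_{n+1}^\circ$ is f.p. It maps to $\Omega$ by $\iota y\mapsto f_n(y)$ and $\tau y\mapsto tf_n(y)$. Since $(N,\Omega)\in\mathcal A$, this map factors through a tight map to an aspherical $B_{n+1}$-set. Call that set $Y_{n+1}$.

Let $A_n$ be the coequalizer of the two maps
$$B\times_{B_n}Y_n\rightrightarrows B\times_{B_{n+1}}Y_{n+1},\qquad(g,y)\mapsto(g,\iota y),\quad(g,y)\mapsto(gt^{-1},\tau y).$$
It is an f.p. $B$-set that maps to $\Omega$. Since $\iota\tau=\tau\iota$, the map $\iota$ induces maps $A_n\to A_{n+1}$. These are tight because the maps $Y^\circ_{n+2}\to Y_{n+2}$ are tight.

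The classes of points in $A_n$ satisfy $[\iota y]=[y]$ and $[\tau y]=t[y]$. So (5.2) shows that $f$ factors through $A_n$ for every $n\ge m$. We will show that one of these sets is aspherical.

The maps $W(A_n)\to W(A_{n+1})$ are onto. Choose $n_0\ge m$ such that for $n\ge n_0$ they are isomorphisms and Lemma 3.1 applies. Put $r=h(A_{n_0})$. Put $d_n=h(Y_n)$, computed over $B_n$.

Compare the presentation of $\mathbb Q[A_n]$ as a cokernel with the chain complex of the Bass–Serre tree,
$$0\to\mathbb Q[B/B_n]\to\mathbb Q[B/B_{n+1}]\to\mathbb Q\to0.$$
For $n\ge n_0$, the snake lemma gives an exact sequence
$$\operatorname{Ind}_{B_n}^BI(Y_n)\to\operatorname{Ind}_{B_{n+1}}^BI(Y_{n+1})\to I(A_n)\to0.$$
Let $U$ be the image of the first map, so that $\dim_D(D\otimes U)\le d_n$. Since $Y_{n+1}$ is aspherical, the long exact Tor sequence gives
$$\dim_D\operatorname{Tor}_1^{\mathbb QB}(D,I(A_n))=\dim_D(D\otimes U)-d_{n+1}+r\le d_n-d_{n+1}+r.\tag{5.3}$$

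Choose $v_1,\dots,v_r\in I(Y_{n_0+1})$ whose images $\bar v_i$ form a basis of $W(A_{n_0})$. Let $n=n_0+1+k$ with $k\geq0$. For $0\le j\le k$, the elements $\tau^j\iota^{k-j}v_i\in I(Y_n)$ map to $t^j\bar v_i\in W(A_n)$. By (2.1), these images are linearly independent over $D_N$, and hence over $D_{B_n}$. Therefore
$$d_n\ge(n-n_0)r.$$
It follows that $d_{n+1}-d_n\le r-1$ cannot hold for all $n\ge n_0$. So $d_{n+1}-d_n\ge r$ for some $n\geq n_0$. For this $n$, (5.3) shows that $A_n$ is aspherical.

**(S5).** Let $M=\bigcap_i\pi_i^{-1}(M_i)$, and let $\lambda:I(A)\to M$ be a module map with $A$ f.p. Tight maps from $A$ to aspherical sets $A'$ exist, since we may take $A'$ to be a point. They all satisfy $h(A')\le h(A)$. Choose one with $h(A')$ maximal and, subject to this, with the fewest orbits. We show that $\lambda$ factors through a map $I(A')\to M$.

Fix $i$. By $(\dagger)$ there is a factorization $A\to A''\to A'$, with $A''$ aspherical and $A\to A''$ tight, such that $\pi_i\lambda$ extends to $\mu_i:I(A'')\to M_i$. The map $W(A'')\to W(A')$ is onto. By maximality it is an isomorphism.

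Let $A^0$ be the image of $A''$ in $A'$. Then $H_2(A^0)$ maps onto $H_2(B;D)$, and $H_1(A^0)$ is a direct summand of $H_1(A')$. So $A^0$ is aspherical. Also $A\to A^0$ is tight and $h(A^0)\ge h(A')$. The choice of $A'$ forces $A^0=A'$.

Extend $\lambda$ to a $D_B$-linear map $\hat\lambda:W(A)\to V$. Since $W(A'')\cong W(A')$, the map $\pi_i\hat\lambda$ kills the kernel of $W(A)\to W(A')$. This holds for every $i$, so $\hat\lambda$ descends to a map $\lambda':W(A')\to V$.

The pullback of $\pi_i\lambda'$ to $W(A'')$ equals the linear extension of $\mu_i$, because they agree on the image of $W(A)$, which is everything. Since $I(A'')\to I(A')$ is onto, $\pi_i\lambda'$ sends $I(A')$ into $M_i$. Hence $\lambda'$ sends $I(A')$ into $M$. ∎

**Proof of Theorem C.** Take $B=G$, and let $A$ be a single free orbit. By Theorem 4.2, Proposition 5.1 and (S1), the module $W(A)\cong D^{h(A)}$ is an $\mathcal A$-module. So there is a map $A\to A'$, with $A'$ aspherical, such that the canonical map $I(A)\to W(A)$ factors through $I(A')$. Thus $W(A)\to W(A')$ has a left inverse.

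Since $H_1(A)=0$, sequence (5.1) shows that $H_1(G;D)\to W(A)$ is injective. By naturality, so is $H_1(G;D)\to W(A')$. Hence $H_1(A')\to H_1(G;D)$ is zero. It is also injective, so $H_1(A')=0$.

The stabilizers $P_1,\dots,P_k$ of orbit representatives of $A'$ are therefore finitely generated and have $b_1^{(2)}(P_i)=0$. Since $A'$ is aspherical, $\bigoplus_i H_2(P_i;D)\to H_2(G;D)$ is onto. ∎

## 6. Hierarchies and Theorem B

Call a subgroup of $G$ *bad* if it is finitely generated and has no finite hierarchy. Bad subgroups are nontrivial. If a bad group splits as a finite graph of finitely generated groups, then some vertex group is bad.

Let $\mathcal B$ be the class of pairs $(L,\Omega)$ such that every bad subgroup of $L$ contains a bad subgroup that fixes a point of $\Omega$.

**Proposition 6.1.** *The class $\mathcal B$ is closed.*

*Proof.* For (S1), treat the two factors in turn. For (S2), apply the hypothesis to an orbit map $B\to\Omega$ with $B$ bad.

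For (S3), apply Lemma 3.2 to such an orbit map. Some vertex stabilizer of the resulting tree is bad. It either fixes a point of $\Omega$ or lies in some $\operatorname{Stab}_L(j)$, where the hypothesis applies.

For (S4), Lemma 3.1 shows that every bad subgroup of $L$ contains a bad subgroup of $\ker\phi$.

For (S5), let $B\le L$ be bad and let $c:B\to M=\bigcap_i\pi_i^{-1}(M_i)$ be a cocycle. The $D_B$-span $V_0$ of $c(B)$ is finite-dimensional. So there is a finite set $F$ of indices such that the maps $\pi_i$, $i\in F$, have common kernel zero on $V_0$. Choose a bad $B'\le B$ that fixes a point of $(M_i)_{\pi_ic}$ for each $i\in F$.

Each $g\in B'\setminus\{1\}$ has the unique fixed point
$$\xi_g=(1-g)^{-1}c(g)\in V_0$$
in $V_c$. Likewise, $\pi_i\xi_g$ is its unique fixed point in $D_{\pi_ic}$. For $i\in F$, the point $\pi_i\xi_g$ is therefore independent of $g$. Hence $\xi=\xi_g$ is independent of $g$, and $B'$ fixes $\xi$.

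Now let $i$ be arbitrary. Some bad, and hence nontrivial, subgroup of $B'$ fixes a point of $(M_i)_{\pi_ic}$. By uniqueness this point is $\pi_i\xi$. So $\xi\in M$. ∎

**Proposition 6.2.** *The module $V=D/\mathbb QG$ is a $\mathcal B$-module for $G$.*

*Proof.* Call a cocycle $c:B\to V$ *removable* if $(B,V_c)\in\mathcal B$. This means that every bad subgroup of $B$ contains a bad subgroup on which $c$ is a coboundary. Finite sums of removable cocycles are removable. By Theorem 4.2 and Proposition 6.1, so is every cocycle that lifts to a cocycle with values in $D$.

Every cocycle on $B$ takes values in the image of $\mathbb QG\,\Delta$ for some finite $\Delta\subset D$. We show by induction on $\kappa(\Delta)$ that all such cocycles, for all $B$, are removable. If $\Delta\subset\mathbb QG$, they are zero.

Otherwise, take $C,\phi,\Delta_0$ from Lemma 2.2, and let $M$ be the image of $\mathbb QC\,\Delta_0$ in $V$. By (2.1), $D_C\cap\mathbb QG=\mathbb QC$ and the sum $\sum_{gC}gM$ is direct. Proposition 4.1, applied with $M^+=V$ to orbit maps, reduces the claim to cocycles $c:B\to M$ with $B\le C$. By (S2) and (S4), we may further assume that $B\le\ker\phi$.

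Choose a model $Z$ for the free orbit $B$. The cocycle $c$ corresponds to a module map $C_1(Z)/\partial C_2(Z)\to M$. Since $C_1(Z)$ is free, we can lift it to
$$\lambda:C_1(Z)\to\mathbb QC\,\Delta_0.$$
Then $\lambda\partial$ takes values in $\mathbb QC$.

Since $B\le\ker\phi$, each component $\lambda_q$ is $\mathbb QB$-linear. The map $\lambda_q\partial$ takes values in $\mathbb QC$, so $\lambda_q$ induces a cocycle $c_q:B\to V$. Since $C_1(Z)$ is finitely generated, $\lambda_q$ takes values in the $\mathbb QG$-span of finitely many nonzero components of elements of $\Delta_0$. By induction, $c_q$ is removable.

Since $C_2(Z)$ is finitely generated, $\lambda_q\partial=0$ for all $q$ outside a finite set $F$. The map $\lambda-\sum_{q\in F}\lambda_q$ therefore vanishes on $\partial C_2(Z)$. So $c-\sum_{q\in F}c_q$ lifts to a cocycle with values in $D$, and is removable. Hence $c$ is removable. ∎

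**Proof of Theorem B.** By [JL, Theorem 1.2], $G$ is homologically coherent, so the results above apply. Suppose that $G$ has a bad subgroup $B$.

By (2.1), the right module $D_B\otimes_{\mathbb QB}\mathbb QG$ embeds in $D$. Since $\operatorname{cd}G\le2$, the functor $H_2(G;-)$ preserves injections. So by Shapiro's lemma, $H_2(B;D_B)$ embeds in $H_2(G;D)=0$. Hence $H_2(B;D)=0$ and
$$H^2(B;D)=\operatorname{Hom}_D(H_2(B;D),D)=0.$$
The connecting map $H^1(B;D/\mathbb QG)\to H^2(B;\mathbb QG)$ is therefore onto. By Proposition 6.2, any finitely many classes in $H^2(B;\mathbb QG)$ restrict to zero on a common bad subgroup of $B$.

Since $B$ is of type $\mathrm{FP}_2$ and $\operatorname{cd}B\le2$, there is a resolution
$$0\to P\to(\mathbb QB)^n\to\mathbb QB\to\mathbb Q\to0$$
with $P$ finitely generated and projective. As a $\mathbb QB$-module, $P$ is a direct summand of some $(\mathbb QG)^m$. So the class in $H^2(B;P)$ represented by $\mathrm{id}_P$ restricts to zero on a bad subgroup $B'\le B$.

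The displayed resolution is also a projective resolution over $\mathbb QB'$. The vanishing of the class says that $P\to(\mathbb QB)^n$ splits over $\mathbb QB'$. Hence $\operatorname{cd}_{\mathbb Q}B'\le1$.

A torsion-free group of rational cohomological dimension at most one is free, by Dunwoody's theorem [Du]. Finitely generated free groups have finite hierarchies. This contradicts the fact that $B'$ is bad. ∎

## 7. Proof of Theorem A

We may assume that $G=\pi_1X$ is nontrivial. We use four known facts about complexes with non-positive immersions:

1. $G$ is locally indicable [W22, Theorem 3.3].
2. $X$ is aspherical, so $\operatorname{cd}G\le2$ [JL, Corollary 2.8].
3. $G$ is homologically coherent [JL, Theorem 1.2].
4. $b_2^{(2)}(P)\le b_1^{(2)}(P)$ for every finitely generated $P\le G$ [JL, Proposition 2.9].

Let $B\le G$ be finitely generated. By (1) and (3), Theorem C applies to $B$. The resulting subgroups $P_i$ have $b_1^{(2)}(P_i)=0$, so (4) gives $b_2^{(2)}(P_i)=0$. Their second homology maps onto that of $B$, so $H_2(B;D)=0$.

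Homology commutes with directed unions of subgroups. Hence $H_2(G;D)=0$, that is, $b_2^{(2)}(G)=0$. By (1) and (2), Theorem B now shows that every finitely generated subgroup of $G$ has a finite hierarchy. In particular, $G$ is coherent. ∎

## References

- [BS] R. Bieri and R. Strebel, *Almost finitely presented soluble groups*, Comment. Math. Helv. 53 (1978).
- [DD] W. Dicks and M. J. Dunwoody, *Groups acting on graphs*, Cambridge University Press, 1989.
- [DHS] W. Dicks, D. Herbera and J. Sánchez, *On a theorem of Ian Hughes about division rings of fractions*, Comm. Algebra 32 (2004).
- [Du] M. J. Dunwoody, *Accessibility and groups of cohomological dimension one*, Proc. London Math. Soc. 38 (1979).
- [F] S. P. Fisher, *On the cohomological dimension of kernels of maps to $\mathbb Z$*, Geom. Topol. 30 (2026).
- [FLS] S. P. Fisher, M. Linton and P. Sánchez-Peralta, *Coherent RFRS groups*, arXiv:2603.16763.
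- [FS] S. P. Fisher and P. Sánchez-Peralta, *On the top-dimensional $L^2$-Betti number of residually poly-$\mathbb Z$ groups*, arXiv:2601.18594.
- [Ge] S. M. Gersten, *Subgroups of word hyperbolic groups in dimension 2*, J. London Math. Soc. 54 (1996).
- [HR] J. Harlander and S. Rosebrock, *Relative vertex asphericity*, arXiv:1912.12512.
- [Ho] J. Howie, *On pairs of 2-complexes and systems of equations over groups*, J. Reine Angew. Math. 324 (1981).
- [J] A. Jaikin-Zapirain, *Free groups are $L^2$-subgroup rigid*, arXiv:2403.09515.
- [JL] A. Jaikin-Zapirain and M. Linton, *On the coherence of one-relator groups and their group algebras*, Ann. of Math. 201 (2025); arXiv:2303.05976.
- [JLS] A. Jaikin-Zapirain, M. Linton and P. Sánchez-Peralta, *Group pairs, coherence and Farrell–Jones Conjecture for $K_0$*, arXiv:2510.23518.
- [JLo] A. Jaikin-Zapirain and D. López-Álvarez, *The strong Atiyah and Lück approximation conjectures for one-relator groups*, Math. Ann. 376 (2020).
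- [KL] D. Kielak and M. Linton, *Virtually free-by-cyclic groups*, arXiv:2302.11500.
- [LW] L. Louder and H. Wilton, *Uniform negative immersions and the coherence of one-relator groups*, Invent. Math. 236 (2024).
- [N] A. Navas, *On the dynamics of (left) orderable groups*, Ann. Inst. Fourier 60 (2010).
- [W04] D. T. Wise, *Sectional curvature, compact cores, and local quasiconvexity*, Geom. Funct. Anal. 14 (2004).
- [W22] D. T. Wise, *Coherence, local indicability and nonpositive immersions*, J. Inst. Math. Jussieu 21 (2022).
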